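\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\R{{\mathcal R}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\P{{\mathcal P}}
\def\H{{\mathcal H}}
\def\D{{\mathcal D}}
\def\Mb{\overline{\mathcal M}}
\def\Rb{\overline{\mathcal R}}
\def\irr{\mathrm{irr}}
\def\ram{\mathrm{ram}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[]{The Kodaira dimension of $\R_{g,4}$ and $\R_{g,6}$ in genus at least nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R_{g,2n}$ be the moduli space of double covers of genus $g$ curves with $2n$ branch points. We prove that $\R_{g,4}$ and $\R_{g,6}$ are of general type for all $g\geq 9$, with the possible exception of $\R_{12,4}$.
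\end{abstract}
\maketitle

\section{Introduction}

Harris and Mumford \cite{HM} showed that a general curve of large genus cannot be written down in terms of free parameters. Since then, a basic problem about any series of moduli spaces has been to find where the unirational members end and those of general type begin. For double covers of curves the problem is motivated by the theory of Prym varieties \cite{Mu}. The double covers of genus $g$ curves with $2n$ branch points form the irreducible moduli space (cf.\ \cite{Bu})
\[
\R_{g,2n}=\left\{(C,D,\eta)\;|\;[C]\in\M_g,\ D\in\Sym^{2n}C\text{ reduced},\ \eta^{2}\simeq\O_C(-D)\right\}.
\]

In the \'etale case, the space $\R_g$ is uniruled for $g=9$ \cite{FV2} and of general type for $g\geq 13$ (see \cite{FL,FJP1,F2} and the references there). Bud \cite{Bu} proved that $\R_{g,2}$ is of general type for $g\geq16$. Knutsen, Lelli-Chiesa and Verra \cite{KLV} used Nikulin surfaces to show that $\R_{g,4}$ is unirational for $2\leq g\leq5$ and that $\R_{g,6}$ is unirational for $g=2,3$. To our knowledge, the literature shows these two spaces to be of general type only when $\M_g$ is. The latter is known for $g\geq22$ \cite{HM,EH,FJP2}, and the recent preprint \cite{F2} reaches down to genus $19$. We prove the following.

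\begin{thm}\label{main}
\begin{itemize}
\item[(a)] The moduli space $\R_{g,4}$ is of general type for $g\geq9$, $g\neq12$.
\item[(b)] The moduli space $\R_{g,6}$ is of general type for $g\geq9$.
\end{itemize}
\end{thm}

Both series thus reach general type in a genus where $\R_g$ is still uniruled and the universal Picard varieties are still unirational \cite{Ve}. We could not decide the case of $\R_{12,4}$, and we prove nothing for $g\leq8$.

The canonical class of $\R_{g,2n}$ is close to a pull-back from the universal Picard variety. One therefore looks for effective divisors of small class on the latter that do not contain the image of $\R_{g,2n}$. For $g\geq12$ we mainly use difference varieties, as Farkas and Ludwig \cite{FL} did in the \'etale case. When parity rules these out, we use branch divisors of difference maps.

In genus $9$, $10$ and $11$ these divisors suffice only for $\R_{10,6}$. In the other five cases we construct divisors from the equations of $C$ in the embedding by $\omega_C\otimes\eta$. The hardest case is $\R_{9,4}$. There $C$ lies on a unique quadric in $\PP^5$, whose discriminant only shows that the canonical class is effective, and bigness comes from the spinor bundles of the quadric. In all five cases we check that the divisors avoid the general double cover by degenerating to a rational normal curve with $g$ bisecant lines. This is the configuration that \cite{KLV} uses to prove unirationality.

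Section \ref{sec:can} reduces Theorem \ref{main} to the construction of divisors, and Section \ref{sec:rnc} describes the degeneration. The remaining sections treat the various cases in decreasing order of the genus. Appendix \ref{app} shows that our pluricanonical forms extend to a resolution of singularities. We work over $\mathbb C$.

\section{The canonical class and the universal Picard variety}\label{sec:can}

Throughout, $g\geq9$ and $n\in\{2,3\}$. We work on stacks, with rational divisor classes, and write $A\geq B$ if $A-B$ is $\QQ$-linearly equivalent to an effective divisor. The classes $\lambda,\delta_i$ on $\Mb_g$ are the usual ones, and
\[ \delta:=\sum_{i\geq0}\delta_i,\qquad \delta':=\sum_{i\geq2}\delta_i,\qquad \kappa:=12\lambda-\delta. \]
We omit pull-backs from the notation. For a family of nodal curves $\pi$ with relative dualizing sheaf $\omega$ we set $\la A,B\ra:=\pi_*(A\cdot B)$. Then $\la\omega,\omega\ra=\kappa$, and every vector bundle $F$ satisfies
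\begin{equation}\label{grr}
c_1(R\pi_*F)=(\rk F)\lambda+\pi_*\ch_2(F)-\tfrac12\la c_1(F),\omega\ra .
\end{equation}

Let $\H\to\Mb_g$ be the relative Hilbert scheme of $2n$ points. Its universal subscheme $D$ avoids the nodes outside codimension two. We set $\xi:=\la D,\omega\ra$ and let $\Delta$ be half the class of the diagonal, so that $\la D,D\ra=2\Delta-\xi$ and $K_{\H/\Mb_g}=\xi-\Delta$. The class $\xi$ is big, because $\omega$ is big and nef on the universal curve.

Let $\Rb$ be the normalization of $\H$ in $\R_{g,2n}$. In codimension one, $\Rb\to\H$ is ramified only along a divisor $\delta^\ram$ over $\delta_0$, with index two (cf.\ \cite{FL,Bu}). Along $\delta^\ram$ the node is replaced by a $(-2)$-curve $E$, and $\eta^2\simeq\O(-D-E)$. Hence the canonical class of $\Rb$ is
\begin{equation}\label{can}
K=13\lambda-2\delta+\xi-\Delta+\delta^\ram .
\end{equation}
The next result is proved in Appendix \ref{app}.

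\begin{prop}\label{ext}
If $K-3\delta_1$ is big, then $\R_{g,2n}$ is of general type.
\end{prop}

Let $\P^\irr_m$ be the part of Caporaso's universal Picard stack \cite{Ca} of degree $-m$, rigidified, that lies over irreducible curves with at most one node. It is smooth, and exceptional components occur only in codimension two. We enlarge it to a smooth stack $\P_m$ by adding line bundles, modulo twisting by components, on all stable curves whose dual graph is a tree with loops.

Let $\tilde\eta$ be the class $\eta+\frac m{2g-2}\omega$, corrected over the separating nodes by a vertical $\QQ$-divisor so as to have degree zero on both sides. We set
\[ \theta:=-\tfrac12\la\tilde\eta,\tilde\eta\ra,\qquad T:=\theta+\tfrac{m^2}{8(g-1)^2}\kappa . \]
On $\P^\irr_m$ this reads $T=-\frac12\la\eta,\eta\ra-\frac m{2g-2}\la\eta,\omega\ra$.

The natural map $\Rb\dashrightarrow\P_n$ is defined in codimension one. We substitute $\eta=-\frac12(D+E)$ and use $\la E,E\ra=-2\delta^\ram$. The vertical correction is orthogonal to $\tilde\eta$ and has non-positive square, so \eqref{can} gives
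\begin{equation}\label{can2}
K\geq 4T+13\lambda-2\delta+\left(\tfrac12-\tfrac n{g-1}\right)\xi .
\end{equation}

\begin{definition}
An effective $\QQ$-divisor $\D$ on $\P^\irr_m$ has \emph{type} $(a,b)$ if
\[ 4T+13\lambda-2\delta_0=\D+a\lambda-b\delta_0. \]
For $m=n$, it is \emph{good} if it does not contain the image of $\R_{g,2n}$. We set
\[ R(a,b):=a\lambda-b\delta_0-(12b-a-1)\delta_1-\tfrac{17}8\delta'. \]
\end{definition}

\begin{lemma}\label{closure}
Let $0\leq m\leq3$ and let $\D$ have type $(a,b)$. Then its closure in $\P_m$ satisfies
\[ 4T+13\lambda-2\delta-3\delta_1=\overline\D+R(a,b)+B, \]
where $B$ is a non-negative combination of the $\delta_i$ with $i\geq1$.
\end{lemma}

\begin{proof}
Write $\overline\D=4T+(13-a)\lambda-(2-b)\delta_0-\sum_{i\geq1}c_i\delta_i$. We have $4T=4\theta+\nu\kappa$ with $0\leq\nu\leq\frac18$.

Take a pencil of plane cubics with base points $p,q$, attach a fixed curve at $q$, and let $\eta$ be $\O(p-q)$ on the tail and constant on the other component. Such families cover $\delta_1\subset\P_m$. They have $\lambda=\kappa=\theta=1$, $\delta_0=12$ and $\delta_1=-1$. Thus $c_1\geq7-\nu+a-12b$.

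For $i\geq2$, move the node of a general curve in $\delta_i$ along one component. The Jacobian is constant and $\eta\mapsto(2g-2)\tilde\eta$ is finite \'etale. So $\delta_i\subset\P_m$ is covered by complete curves with $\theta=\lambda=\delta_0=0$ and $\kappa=-\delta_i>0$. This gives $c_i\geq-\nu$, and the lemma follows.
\end{proof}

By \eqref{can2}, a good divisor $\D$ of type $(a,b)$ therefore gives on $\Rb$ the inequality
\begin{equation}\label{key}
K-3\delta_1\geq\overline\D+\left(\tfrac12-\tfrac n{g-1}\right)\xi+R(a,b),\qquad\text{with }\overline\D\geq0 .
\end{equation}

We will combine this with known effective divisors $s\lambda-\delta_0-\sum b_i\delta_i$ on $\Mb_g$ without boundary components. They exist with $s\leq s_g$, where
\[ s_{10}=7,\quad s_{12}=\tfrac{4415}{642},\quad s_{13}=6.76,\quad s_{16}=\tfrac{407}{61},\quad s_{18}=\tfrac{302}{45}, \]
by \cite{FP}, \cite{FV1}, \cite{FJP1}, \cite{F1} and \cite{EH}, respectively. By \cite[Thm.~1.1]{FP} they satisfy $b_1\geq12-s$ and $b_i\geq6i+18-(i+1)s$ for $2\leq i\leq9$. For the other $g\leq21$ we take a Brill--Noether divisor \cite{EH}, which has $s=s_g:=6+\frac{12}{g+1}$ and $b_i=\frac{6i(g-i)}{g+1}$.

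\begin{prop}\label{crit}
Let $g\leq21$ and assume that there is a good divisor of type $(a,b)$. Then $\R_{g,2n}$ is of general type in each of the following cases:
\begin{itemize}
\item[(i)] $a/b\geq s_g$, and either $b\geq\frac12$, or $b\geq\frac38$ and $g\leq11$;
\item[(ii)] $K-3\delta_1\geq\varepsilon\lambda$ for some $\varepsilon>0$.
\end{itemize}
\end{prop}

\begin{proof}
The coefficient of the big class $\xi$ in \eqref{key} is positive. For $i\geq2$ the divisors above have $b_i\geq\frac92$, and $b_i\geq6$ if $g\leq11$. Hence $R(a,b)\geq0$ in case (i). In case (ii), note that $R(a,b)+M\lambda\geq0$ for $M\gg0$, because $\lambda$ is big on $\Mb_g$. In both cases $K-3\delta_1$ is big and Proposition \ref{ext} applies.
\end{proof}

\section{Rational normal curves with bisecant lines}\label{sec:rnc}

Set $N:=g-1-n$. Outside codimension two in $\P_n^\irr$, the line bundle $L:=\omega\otimes\eta$ is nonspecial and embeds an irreducible curve in $\PP^{N-1}$. Indeed, the failure locus in a Jacobian has dimension at most $n+4\leq g-2$. Let $V:=\pi_*L$, and let $I_k$ be the kernel of $\Sym^kV\to\pi_*L^k$.

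We twist $L$ formally by a $\QQ$-line bundle from the base so that $c_1(V)=0$, and set $P:=c_1(\pi_*L^2)$. Then \eqref{grr} gives
\begin{equation}\label{classes}
\la L,L\ra=P+\lambda,\qquad\la L,\omega\ra=P+3\lambda,\qquad c_1(\pi_*L^3)=3P+\lambda,
\end{equation}
and $NP=(2g-2)T+(7N-2n)\lambda-N\delta_0$. Types can thus be read off from
\begin{equation}\label{type}
(g-1)(4T+13\lambda-2\delta_0)=2NP+(18n-g+1)\lambda-2n\delta_0 .
\end{equation}
These formulas also hold for $n=0$.

\begin{lemma}\label{limit}
Let $C_0\subset\PP^{N-1}$ be the union of a rational normal curve $\Gamma$ and $g$ disjoint lines $\ell_i$, each meeting $\Gamma$ at two distinct points. Then $C_0$ is a flat limit of curves $C$ embedded by $\omega_C\otimes\eta$, with $(C,D,\eta)\in\R_{g,2n}$. The limit of $D$ can be any set of $2n$ smooth points of $C_0$ on $\Gamma$.
\end{lemma}

\begin{proof}
Take a smoothing of $C_0$ with regular total space and extend the given points to a divisor $D$. The line bundle $\O(-D-\sum\ell_i)$ has degree $2$ on each $\ell_i$ and degree $-2n-2g$ on $\Gamma$, so it has a square root $\eta$ near $C_0$. Then $\omega\otimes\eta$ has the same multidegree as $\O_{C_0}(1)$. Any two line bundles of this multidegree differ by an automorphism of $C_0$ rescaling the lines. Since $h^1(\O_{C_0}(1))=0$, the embedding extends.
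\end{proof}

We will also use \cite[Prop.~3.1]{KLV}. It states that sending a quadric through $\Gamma$ to the set of bisecant lines contained in it identifies $|\mathcal I_\Gamma(2)|$ with the system of curves of degree $N-3$ in $\Sym^2\Gamma=\PP^2$.

\section{The cases $g\geq12$ and $\R_{10,6}$}

The goal of this section is the following.

\begin{thm}\label{large}
The space $\R_{g,4}$ is of general type for $g\geq13$. The space $\R_{g,6}$ is of general type for $g=10$ and for $g\geq12$.
\end{thm}

\begin{prop}\label{diff}
There is a good divisor of type $(a,b)$, where
\begin{itemize}
\item[(i)] $b=\frac{(g-2)^2+n^2-1}{(g-1)(g-2)}$ and $a=10b-3$, if $g-n$ is odd;
\item[(ii)] $b=\frac{(g-2)^2+n^2}{(g-1)(g-2)}$ and $a=10b-3-\frac2{g-1}$, if $g-n$ is even.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $p+q=g-1$ and $p-q=m$, and let $Q$ be the dual of the kernel of $\pi^*\pi_*\omega\to\omega$. The determinant of cohomology of $\bigwedge^qQ\otimes\eta^{-1}$ defines a divisor $\D_{p,q}$ on $\P^\irr_m$. By \cite{FMP}, over a smooth non-hyperelliptic curve it is the difference divisor $\{\eta^{-1}\in\Sym^pC-\Sym^qC\}$. We have $c_1(Q)=\omega-\lambda$ and $\pi_*\ch_2(Q)=-\kappa/2$, so \eqref{grr} gives
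\begin{equation}\label{dpq}
\D_{p,q}=\binom{g-1}q\Big(T-\lambda+\frac{pq}{(g-1)(g-2)}(\kappa-2\lambda)\Big).
\end{equation}
For $m=n$ a multiple of this has the stated type.

To see that it is good, let $C$ be hyperelliptic with pencil $A$, and let $\vartheta$ be a non-effective theta characteristic. Put $\eta^{-1}=\vartheta-qA$. Then $\eta^{-2}=nA$ has a reduced divisor, and $\eta^{-1}$ does not lie in $\Sym^pC-\Sym^qC=W_{g-1}-qA$.

(ii) Let $p+q=g$ and $p-q=n$. Let $f$ be the map to $\P_n^\irr$ that sends a pair of effective divisors $(D_1,D_2)$ of degrees $p,q$, supported at smooth points, to $\O(D_2-D_1)$. Outside a subset of codimension two of $\P_n^\irr$, the map $f$ is finite of degree $\binom gq$ and $D_1\cap D_2=\emptyset$. Indeed, over a general point of $\delta_0$ no point of $D_1+D_2$ can tend to the node. If exactly one did, the limit would not be a line bundle. If more did, the limit would depend on at most $g-2$ parameters after pull-back to the normalization.

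The ramification divisor of $f$ has class
\[ \tfrac12\sum_i\la D_i,\omega-D_i\ra-\lambda=T-\lambda+\tfrac{2q-1}{2g-2}\la D_1,\omega\ra+\tfrac{2p-1}{2g-2}\la D_2,\omega\ra . \]
On the universal curve over $\P_n^\irr$, the push-forward of $D_2$ is the horizontal part of the pull-back of $\D_{p,q-1}$ by $x\mapsto\eta(-x)$. Intersecting this pull-back with $\omega$ and using \eqref{dpq}, we find
\[ f_*\la D_2,\omega\ra+B=\binom{g-1}{q-1}\Big((2g-2)(T-\lambda)+\frac{p\,\kappa}{g-1}+\frac{2p(q-1)}{g-2}(\kappa-2\lambda)\Big). \]
Here $B$ is an effective divisor coming from vertical components. It avoids the pairs $(C,\eta)$ with $C$ smooth and finite fibre. The same formula holds for $D_1$, with $p$ and $q$ exchanged. So the branch divisor of $f$, plus multiples of the two vertical terms, has class
\[ \frac{4pq}g\binom gq\Big(T-\lambda+\frac{\lambda}{2g-2}+\frac{2pq-g}{2(g-1)(g-2)}(\kappa-2\lambda)\Big), \]
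a multiple of which has the stated type.

Again let $C$ be hyperelliptic, let $W$ be a sum of $g$ distinct Weierstrass points, and put $\eta^{-1}=W-qA$. Then $\eta^{-2}=nA$. Up to the hyperelliptic involution and a translation, $f$ is the sum map to $\Sym^gC$ followed by the Abel map. Since $W$ is reduced and $h^0(W)=1$, the map $f$ is finite \'etale over $\eta$. Hence the divisor is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
The general fibre of $\R_{g,2n}\to\M_g$ is birational to an \'etale cover of $\Sym^{2n}C$, which is of general type. For $g\geq22$ the base is also of general type, and we conclude by \cite{Vi}.

For $g\leq21$ the following table lists the ratios $a/b$ of Proposition \ref{diff}, rounded down, and $s_g$, rounded up.
{\footnotesize
\[
\begin{array}{c|ccccccccccc}
g&10&12&13&14&15&16&17&18&19&20&21\\\hline
n=2&&&6.80&&6.82&6.71&6.84&6.73&6.85&6.76&6.86\\
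n=3&7&6.94&6.78&6.92&6.78&6.91&6.79&6.90&6.80&6.90&6.81\\
s_g&7&6.88&6.76&6.80&6.75&6.68&6.67&6.72&6.60&6.58&6.55
\end{array}
\]}
As $b>\frac12$, Proposition \ref{crit}(i) settles all cases except $\R_{14,4}$.

For $\R_{14,4}$, Proposition \ref{diff} and \eqref{key} give
\begin{equation}\label{14a}
K-3\delta_1\geq\tfrac9{26}\xi+R\left(\tfrac{19}3,\tfrac{37}{39}\right).
\end{equation}
On $\P_0^\irr$ let $M$ be the kernel of $\pi^*V\to L$. The determinant of $\bigwedge^6V\to R\pi_*(\bigwedge^5M\otimes L)$ vanishes where $K_{4,2}(C,L)\neq0$. It is non-zero at a general Prym curve, because the Prym--Green conjecture has been verified in genus $14$ \cite{CEFS}. By \eqref{grr} and \eqref{classes} its class is $30(7P-4\lambda)$, a multiple of which has type $(\frac17,0)$.

We pull this divisor back by $\eta\mapsto\eta(x_i+x_j)$ and average over the pairs $x_i+x_j\leq D$. This is allowed, since the images of these maps contain the Prym curves in their closures. As in \eqref{can2}, the average of $4T$ is at most $\frac12\xi+\frac13\Delta+\delta^\ram$. So \eqref{can} and Lemma \ref{closure} give
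\begin{equation}\label{14b}
K-3\delta_1\geq\tfrac12\xi-\tfrac43\Delta+R\left(\tfrac17,0\right).
\end{equation}
Averaging the determinantal divisors $\{h^0(4x_1+4x_2+3x_3+3x_4)\geq2\}$ of \cite{Lo} gives $8\xi-\frac{73}6\Delta-\lambda\geq0$. We add \eqref{14a} and \eqref{14b} with weights $\frac35$ and $\frac25$, and subtract $\frac1{20}$ of this last class from the right-hand side. The result is
\[ K-3\delta_1\geq\tfrac1{130}\xi+\tfrac1{20}\lambda+R\left(\tfrac{27}7,\tfrac{37}{65}\right)\geq\tfrac1{130}\xi, \]
where the second inequality uses the Brill--Noether divisor. Proposition \ref{ext} applies.
\end{proof}

\section{The case $\R_{11,4}$}

This section is devoted to the following result.

\begin{thm}\label{114}
The space $\R_{11,4}$ is of general type.
\end{thm}

Here $L$ embeds $C$ in $\PP^7$ with degree $18$. For $x\in C$ we write $V_x:=H^0(L(-x))$.

\begin{lemma}\label{syz}
Let $C_0\subset\PP^7$ be the union of $\Gamma$ and $11$ general bisecant lines, and let $x\in\Gamma$ be general. Then $\dim I_2=10$ and $V_x\otimes I_2\to\Sym^3V$ is injective.
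\end{lemma}

\begin{proof}
The first claim follows from \cite[Prop.~3.1]{KLV}. Let $S_k$ be the space of polynomials in $t$ of degree at most $k$, so that $V=S_7$. The quadrics through $\Gamma$ form the space $\bigwedge^2S_6$ of alternating polynomials in $(u,v)$. Such a quadric contains the bisecant through $u,v$ exactly when the polynomial vanishes at $(u,v)$.

By the Eagon--Northcott complex, the linear syzygies of $\Gamma$ are spanned, inside $S_7\otimes\bigwedge^2S_6$, by the products $l(t)h(t,u,v)$ with $l\in S_1$ and $h\in\bigwedge^3S_6$. Dividing by $(t-u)(t-v)$ gives $l(t)(u-v)$ times a symmetric polynomial. This is an element of $S_5\otimes\bigwedge^2S_5$ with zero image in $\bigwedge^3S_5$.

Let $F\subset\bigwedge^2S_5$ consist of the $h$ such that $h/(u-v)$ vanishes at our $11$ points of $\Sym^2\Gamma$. It suffices to show that no non-zero element of the kernel of $S_5\otimes F\to\bigwedge^3S_5$ vanishes at $t=x$. By semicontinuity we may take $x=-1$ and the pairs $(0,\infty)$, $(\zeta,\zeta)$, $(i\zeta,-i\zeta)$ with $\zeta^5=1$. With $e_j=t^j$ and $e_{jk}=e_j\wedge e_k$, a basis of $F$ is then
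\[ e_{15}-2e_{24},\quad e_{25}+e_{34}-2e_{02},\quad e_{03}+e_{12}-2e_{35},\quad e_{04}-2e_{13}. \]
Grading by the sum of the indices modulo $5$, one checks that $S_5\otimes F\to\bigwedge^3S_5$ is surjective. Its kernel is spanned by the rows of
\[
\begin{pmatrix}
e_5&-2e_4&-8e_3&4e_2\\
e_1&-8e_0-4e_5&2e_4&-6e_3\\
-6e_2&2e_1&-4e_0-8e_5&e_4\\
4e_3&-8e_2&-2e_1&e_0
\end{pmatrix}.
\]
At $t=-1$ the determinant of this matrix has absolute value $1440$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{114}]
Let $M_x$ be the kernel of $V_x\otimes\O_C\to L(-x)$. Then $\chi(\bigwedge^2M_x\otimes L)=35=\dim\bigwedge^3V_x$. The quotient $H^0(\bigwedge^2M_x\otimes L)/\bigwedge^3V_x$ injects into the kernel of $V_x\otimes I_2\to\Sym^3V$. By Lemmas \ref{limit} and \ref{syz}, the determinant of $\bigwedge^3V_x\to R\Gamma(\bigwedge^2M_x\otimes L)$ therefore defines a divisor $J$ on the universal curve, and $J$ is finite over a general double cover. From
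\[ [\textstyle\bigwedge^2M_x]=[\bigwedge^2V_x]-[V_x\otimes L(-x)]+[L^2(-2x)] \]
and \eqref{classes} we get $J=\omega+4P-\lambda$.

The class $\omega+\frac1{80}\kappa$ is ample on the universal curve over $\Mb_{11}$. Intersecting $J$ with a general member of a multiple of it and pushing forward, we obtain a good divisor of class $4P-\lambda+\frac1{16}\kappa$. By \eqref{type}, $\frac25$ of it has type $(\frac{27}{10},\frac38)$. Since $s_{11}=7$, Proposition \ref{crit}(i) applies.
\end{proof}

\section{The cases $\R_{11,6}$ and $\R_{10,4}$}

We now prove:

\begin{thm}\label{104}
The spaces $\R_{11,6}$ and $\R_{10,4}$ are of general type.
\end{thm}

In both cases the curve lies in $\PP^6$. We use linkage by quadrics, as Verra \cite{Ve} did for unirationality.

\begin{lemma}\label{cube}
Let $C_0\subset\PP^6$ be the union of $\Gamma$ and $g$ general bisecant lines.
\begin{itemize}
\item[(i)] If $g=10$, then $\dim I_2=5$ and $I_2$ cuts out a nodal curve $C_0\cup C_0'$, with $C_0'$ connected of arithmetic genus $10$.
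\item[(ii)] If $g=11$, then $\dim I_2=4$ and no quadric containing $C_0$ is singular at a point of $C_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $X$ be the intersection of five general pairs of hyperplanes. It is a nodal union of $32$ lines whose dual graph is the cube $\{0,1\}^5$. The six lines of weight at most one form a tree spanning $\PP^6$, which is a limit of rational normal curves. The ten lines of weight two are disjoint bisecants to this tree. So the union $Y$ of these $16$ lines is a limit of curves $C_0$.

The residual curve $Y'$ has the same shape. In particular it has genus $10$ and $h^1(\O_{Y'}(1))=0$. Since $\mathcal I_{Y/X}(2)\simeq\omega_{Y'}(-1)$, every quadric through $Y$ contains $X$. Thus $Y$ has the properties in (i), and these are open.

(ii) Let $Y$ now be the union of $\Gamma$ and ten of the lines. By (i), the differentials of the five quadrics through $Y$ have rank five along $Y$, except at finitely many points where the rank is four. So only finitely many of these quadrics are singular somewhere on $Y$. By \cite[Prop.~3.1]{KLV} a general eleventh bisecant lies on none of them. As the eleven lines play symmetric roles, (ii) follows.
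\end{proof}

\begin{proof}[Proof of Theorem \ref{104}]
In both cases $\Sym^kV\to\pi_*L^k$ is surjective at a general double cover for $k=2$, by Lemmas \ref{limit} and \ref{cube}. Since $L$ is nonspecial and globally generated, $V\otimes\pi_*L^2\to\pi_*L^3$ is surjective, so the same holds for $k=3$. Let $B_k$ be the effective divisor defined by the cokernel of $\Sym^kV\to\pi_*L^k$. Then $7B_2-B_3$ is effective, and
\[ c_1(I_2)=B_2-P,\qquad c_1(I_3)=B_3-3P-\lambda. \]

\emph{The space $\R_{11,6}$.} On the universal curve consider the map $I_2\to\mathcal N^\vee\otimes L^2$ between bundles of ranks $4$ and $5$, where $\mathcal N$ is the normal bundle of the curve. Its degeneracy locus is finite over $\P_3^\irr$, since no quadric is singular along a non-degenerate curve. By Lemma \ref{cube}(ii) it is empty over a general double cover. It therefore has the expected codimension two.

We have $[\mathcal N^\vee]=[V\otimes L^{-1}]-[\O]-[\Omega_\pi]$. With $Z$ the locus of nodes, this gives
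\[ c_1(\mathcal N^\vee\otimes L^2)=3L-\omega,\qquad c_2(\mathcal N^\vee\otimes L^2)=5L^2-L\omega+\omega^2-Z. \]
By Porteous' formula and \eqref{classes}, the degeneracy locus pushes forward to $35P+14\lambda-2\delta_0-31B_2$. Adding $31B_2$ and dividing by $25$, we get a good divisor of type $(\frac{96}{25},\frac{13}{25})$. Proposition \ref{crit}(i) applies.

\emph{The space $\R_{10,4}$.} Near a general double cover, $I_2$ links $C$ to a connected nodal curve $C'$ of genus $10$. Linkage gives
\begin{equation}\label{link}
H^0(\omega_{C'})\simeq\mathcal E:=(I_3/VI_2)\otimes(\det I_2)^{-1}.
\end{equation}
The sheaf $\mathcal E$ has rank $10$, and $c_1(\mathcal E)=14P-\lambda+B_3-17B_2$. As $\lambda$ is semiample, there is a section $s$ of some $k\lambda$ on $\Mb_{10}$ that does not vanish at the stable model of $C'$. By \eqref{link} it defines a rational section of $(\det\mathcal E)^k$. We claim that this section has no poles.

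Let $\O$ be the local ring at a prime divisor of a chart of $\P_2^\irr$. Let $\mathcal C'\subset\PP^6_\O$ be the closure of the generic residual curve, with ideal $\mathfrak a$ in $A:=\Sym V$. Comparing the Koszul complex of $I_2\subset\mathfrak a$ with a free resolution of $A/\mathfrak a$ gives a map
\[ H^0(\omega_{\mathcal C'/\O})=\Ext^5_A(A/\mathfrak a,A(-7))_0\longrightarrow(\Sym^3V/VI_2)\otimes(\det I_2)^{-1}. \]
This does not require the five quadrics to cut out a curve in the special fibre. The map extends \eqref{link}, and it lands in $\mathcal E$ because $\Sym^3V/I_3$ is torsion free. After base change, the Hodge bundle of the stable reduction of $\mathcal C'$ is contained in $H^0(\omega_{\mathcal C'/\O})$. This proves the claim.

Adding $17B_2-B_3$, we obtain a good divisor of class $14P-\lambda$. By \eqref{type}, $\frac19$ of it has type $(\frac{28}9,\frac49)$. Since $s_{10}=7$, Proposition \ref{crit}(i) applies.
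\end{proof}

\section{The case $\R_{9,6}$}

We will show the following.

\begin{thm}\label{96}
The space $\R_{9,6}$ is of general type.
\end{thm}

In genus $9$ we need a quantitative form of the bigness of $\xi$.

\begin{lemma}\label{two}
For $g=9$ one has $G:=\xi+n(7\lambda-\delta_0-4\delta_1-5\delta')\geq0$.
\end{lemma}

\begin{proof}
The $K3$ divisor of \cite{FP} on $\Mb_{10}$ has class $7\lambda-\delta_0-5\delta_1-\sum_{i\geq2}b_i\delta_i$ with $b_i\geq6$. Pull it back by the gluing map $\Mb_{9,2}\to\Mb_{10}$ and discard the components lying over reducible curves of genus $9$. We get an effective class
\[ \omega_1+\omega_2+7\lambda-\delta_0-3\Delta_{12}-\sum c_BB. \]
Here $\omega_j$ is pulled back from the universal curve, $\Delta_{12}$ is the diagonal, and $B$ runs over the divisors lying over $\delta_1,\dots,\delta_4$.

Let $B$ lie over $\delta_i$. If both points are on the same component, then $c_B\geq5$. Otherwise let the component of genus $i$ move in a pencil, with the node and the marked point at base points. For $i=1,2,3,4$ we use plane cubics, curves of bidegree $(2,3)$, plane quartics and curves of bidegree $(3,3)$. These pencils cover $B$, and $(\lambda,\delta_0)$ equals $(1,12)$, $(2,20)$, $(3,27)$, $(4,34)$. They also have $\omega_1+\omega_2=1$ and $B=-1$. Hence $c_B\geq4$ if $i=1$ and $c_B\geq5$ otherwise. Averaging over the pairs of points of $D$ gives the lemma.
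\end{proof}

For $\R_{9,6}$ the curve has degree $13$ in $\PP^4$ and $\pi_*L^3$ has rank $31$. The proof of the next lemma uses Kempf's theorem in the manner of \cite{MS}.

\begin{lemma}\label{git}
There is a curve $C_0\subset\PP^4$ as in Lemma \ref{limit}, with nine lines, such that $\dim I_3=4$ and $[I_3]\in\mathrm{Gr}(4,\Sym^3V)$ is $SL(V)$-semistable.
\end{lemma}

\begin{proof}
Let $\PP^4$ be the space of traceless symmetric $3\times3$ matrices $A$. We denote the diagonal entries by $d_i$, and put $y_i=A_{jk}$ for $\{i,j,k\}=\{1,2,3\}$. The matrices of rank one form a rational normal quartic $\Gamma$, whose ideal is generated by the cofactors $A^*_{ij}$. As $v$ runs over the nine vectors $e_i$ and $e_j\pm e_k$, the lines $\ell_v=\{Av=0\}$ are disjoint bisecants to $\Gamma$.

On $\ell_v$ the matrix $A^*$ is proportional to $vv^t$. So a cubic $\sum l_{ij}A^*_{ij}$, with $l_{ij}=l_{ji}$ linear, contains $\ell_v$ if and only if $\sum v_iv_jl_{ij}$ vanishes on $\ell_v$. The vector $e_i$ imposes two conditions on $l_{ii}$. Given the $l_{ii}$, the vectors $e_j\pm e_k$ impose four independent conditions on $l_{jk}$, since their lines are disjoint. Hence $\dim I_3=22-18=4$. A basis consists of $\det A$ and the three cubics
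\[ (d_j-d_k)(y_jy_k-d_iy_i). \]

The signed permutation matrices preserve $I_3$, and $V=\la d_i\ra\oplus\la y_i\ra$ is a sum of two non-isomorphic irreducible representations. By \cite{Ke}, an unstable point would be destabilized by an invariant flag. So it suffices to test the grading by the degree in the $y_i$. The Pl\"ucker vector of $I_3$ has terms of degrees $0+3\cdot1=3$ and $3+3\cdot2=9$. These lie on either side of the mean $4\cdot3\cdot\frac35$, so the point is semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{96}]
The maximal minors of $\Sym^3V\to\pi_*L^3$ form a section of $\bigwedge^4\Sym^3V\otimes\det\pi_*L^3$. We apply to it an invariant that does not vanish at the point of Lemma \ref{git}. By Lemma \ref{limit} this gives a good divisor of class $3P+\lambda$. By \eqref{type}, $\frac5{12}$ of it has type $(\frac{16}3,\frac34)$. Now \eqref{key}, Lemma \ref{two} and the Brill--Noether divisor, of slope $\frac{36}5$, give
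\[ K-3\delta_1\geq\tfrac18G+\tfrac{65}{24}\lambda-\tfrac38\delta_0-\tfrac76\delta_1-\tfrac14\delta'\geq\tfrac1{120}\lambda . \]
Proposition \ref{crit}(ii) applies.
\end{proof}

\section{The case $\R_{9,4}$}

The following result completes the proof of Theorem \ref{main}.

\begin{thm}\label{94}
The space $\R_{9,4}$ is of general type.
\end{thm}

The curve now has degree $14$ in $\PP^5$ and lies on a quadric $Q$. If $Q$ is smooth, it is a Grassmannian of lines in $\PP^3$ in two ways. The two tautological quotient bundles $S$ and $S'$ have determinant $\O_Q(1)$ and fit in a sequence
\begin{equation}\label{spinor}
0\longrightarrow S'^\vee\longrightarrow W\otimes\O_Q\longrightarrow S\longrightarrow0,\qquad\dim W=4 .
\end{equation}

\begin{lemma}\label{scroll}
Let $C_0\subset\PP^5$ be the union of $\Gamma$ and nine general bisecant lines, and let $Z$ consist of three general points of $\Gamma$. Then $C_0$ lies on a unique quadric $Q$, this quadric is smooth, and $h^0(C_0,S(Z))=h^0(C_0,S'(Z))=4$.
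\end{lemma}

\begin{proof}
By \cite[Prop.~3.1]{KLV}, $Q$ is unique and is a general quadric through $\Gamma$. The nine lines are general points of the smooth plane cubic $J$ of bisecants contained in $Q$. The quadric is smooth, as the example $x_0x_5+x_1x_4-2x_2x_3$ shows.

Rational quintics in the Grassmannian form an irreducible family, and $\Gamma$ is a general one. Hence $S|_\Gamma\simeq\O(2)\oplus\O(3)$, and the lines parametrized by $\Gamma$ sweep out a general projection $F\subset\PP^3$ of a rational normal scroll. This is a quintic surface with ordinary singularities. A pair $x+y$ lies in $J$ when the corresponding rulings meet, at a point $z(x,y)$ of the double curve.

On the bisecant through $x,y$ the bundle $S$ is $\O\oplus\O(1)$, and its trivial quotient is evaluation at $z(x,y)$. A section in the $13$-dimensional space $H^0(\Gamma,S(Z))$ thus extends over this line if and only if the linear forms it defines on the two rulings agree at $z(x,y)$. The extension is then unique.

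Suppose that a section satisfies this condition for general $x+y\in J$. Its polar part at a point of $Z$ is a linear form on a general ruling. This form vanishes at the three points where the ruling meets the double curve, so it is zero. The section is therefore regular and descends to a section of $\O_F(1)$. Since $h^0(\O_F(1))=4$, the conditions parametrized by $J$ have total rank nine. As $J$ is irreducible, nine general ones are independent. The same argument applies to $S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{94}]
The maximal minors of $\Sym^2V\to\pi_*L^2$, a map between bundles of ranks $21$ and $20$, form a section of $\Sym^2V\otimes\O(P)$. Its discriminant has class $6P$ and is good by Lemmas \ref{limit} and \ref{scroll}. Let $\D$ be $\frac14$ of it. By \eqref{type}, $\D$ has type $(\frac72,\frac12)$. Thus \eqref{key} and Lemma \ref{two} give
\begin{equation}\label{eff}
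K-3\delta_1\geq\overline\D+\tfrac14G+\tfrac12\delta_1+\tfrac38\delta'\geq\overline\D+\tfrac12\delta_1+\tfrac38\delta' .
\end{equation}
No multiple of $\lambda$ is left over, so we need a second divisor.

Let $U\subset\Rb$ be the complement of $\overline\D$, $\delta_1$ and $\delta'$. We discard subsets of codimension two. These include the locus where $L$ is special, since there $D$ is linearly equivalent to twice an effective divisor. Over $U$ the curve lies on a unique quadric, which is smooth, and $P=0$. Moreover, \eqref{can2} is an equality on $U$, so
\begin{equation}\label{KU}
4K=\xi+14\lambda-2\delta_0\quad\text{on }U.
\end{equation}
Write the normalized bundle as $L=\omega-\frac12(D+E)-\pi^*c$. From $\la L,\omega\ra=3\lambda$ we get
\[ 32c=18\lambda-2\delta_0-\xi,\qquad\la L,D\ra=\tfrac32\xi-\Delta-4c . \]

After a finite base change, the points of $D$ are ordered and \eqref{spinor} exists in families, with $c_1(W)=0$ and $c_1(S)=c_1(S')=L$. Let $Z\leq D$ have degree three. Then $\chi(S(Z))=4$, and $W$ injects into $H^0(S(Z))$ because the curve is non-degenerate. By Lemmas \ref{limit} and \ref{scroll}, the determinant of $W\to R\pi_*S(Z)$ defines an effective divisor. By \eqref{grr} its class is
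\[ -2\lambda-\pi_*\ch_2(S)+\tfrac12\la L,\omega\ra-\la L,Z\ra-\la Z,Z-\omega\ra . \]
The same holds for $S'$, and $\pi_*(\ch_2S+\ch_2S')=0$ by \eqref{spinor}. We average over $S$ and $S'$ and sum over the four choices of $Z$. This gives, on $U$,
\[ 0\leq-2\lambda-3\la L,D\ra+6\xi-4\Delta=\tfrac18\left(9\xi-8\Delta+38\lambda-6\delta_0\right). \]
Together with \eqref{KU} and the Brill--Noether divisor, this yields
\[ 36K\geq88\lambda-12\delta_0\geq\tfrac85\lambda\quad\text{on }U. \]
So $36K+M(\overline\D+\delta_1+\delta')\geq\frac85\lambda$ on $\Rb$ for some $M>0$. By \eqref{eff} we conclude that $K-3\delta_1\geq\varepsilon\lambda$ for some $\varepsilon>0$. Proposition \ref{crit}(ii) applies.
\end{proof}

\appendix

\section{Extension of pluricanonical forms}\label{app}

We adapt the Reid--Tai analysis of \cite{HM,FL}. If an operator of finite order has eigenvalues $e^{2\pi ia_j}$ with $0\leq a_j<1$, its \emph{age} is $\sum a_j$. We use the following result of \cite[\S1]{HM}. A non-trivial automorphism of a smooth curve of genus at least two has age at least $1$ on $H^0(\omega^2)$, with three exceptions. These are the hyperelliptic involution in genus $2$, of age $0$, and the bielliptic involution in genus $2$ and the hyperelliptic involution in genus $3$, both of age $\frac12$.

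For a node $e$ of a stable curve, put $w_e=\frac12$ if $e$ is non-separating, $w_e=4$ if $e$ cuts off a tail of genus one, and $w_e=1$ otherwise.

\begin{lemma}\label{age}
Let $\sigma\neq1$ be an automorphism of a stable curve $C$ of genus at least $4$, of age $\alpha$ on $H^0(\omega_C^2)$. For each node $e$ whose two branches are fixed by $\sigma$, let $a_e$ be the age of $\sigma$ on the smoothing parameter of $e$. Then $\alpha+\sum w_ea_e\geq1$.
\end{lemma}

\begin{proof}
We may assume that $\alpha<1$. The space $H^0(\omega_C^2)$ is an extension of the permutation representation on the nodes by $\bigoplus_ZH^0(\omega_Z^2(P_Z))$. Here $Z$ runs over the normalized components and $P_Z$ is the set of branches of nodes on $Z$. A cycle of $m$ summands of dimension $c$ has age at least $c(m-1)/2$. In particular $\sigma$ moves at most one pair of nodes, and such a pair contributes $\frac12$.

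\emph{Step 1. If $\sigma$ moves a point of $P_Z$, then $\sigma^2$ is the identity on $Z$.}

Suppose first that $\sigma Z\neq Z$, and let $c=h^0(\omega_Z^2(P_Z))$, so that $c\leq1$. If $Z$ contained no fixed node, then $|P_Z|\leq2$ and $c=1$, giving $\alpha\geq1$. So $Z$ contains a fixed node. Every such node joins $Z$ to $\sigma Z$, and $\sigma^2Z=Z$. If $c=1$, no node is moved, so $C=Z\cup\sigma Z$ has genus at most $3$. Hence $Z$ is rational with three branches. At most one of them belongs to a moved node, as otherwise again $C=Z\cup\sigma Z$. So $\sigma^2$ fixes all three.

Suppose now that $\sigma Z=Z$ and $\sigma^2|_Z\neq1$. Then $Z$ has genus at most one. Let $O\subset P_Z$ be a non-trivial orbit. If $|O|=4$, a pair of nodes is moved and $-1$ is an eigenvalue on $H^0(\omega_Z^2(O))$, so $\alpha\geq1$. If $|O|=2$, then $Z$ is elliptic and $\sigma$ acts on $H^0(\omega_Z)$ by a root of unity $\zeta$ of order $4$ or $6$. The eigenvalues on $H^0(\omega_Z^2(O))$ are $\zeta^2$ and $-\zeta$. Their age is at least $1$ unless $\zeta=-i$, when it is $\frac34$. In that case a further orbit in $P_Z$ adds at least $\frac14$, and if there is none, a pair of nodes is moved. In all cases $\alpha\geq1$, a contradiction.

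\emph{Step 2.} By Step 1 we can smooth equivariantly all nodes that have a moved branch. This changes neither $\alpha$ nor the $w_e$ and $a_e$. So we may assume that $\sigma$ fixes all branches. Each point added to a stable pointed curve adds the eigenvalue of $\sigma$ on its cotangent line. A component on which $\sigma$ is non-trivial is therefore one of the following, where $\rho$ is the age at its branches:
\begin{itemize}
\item[(1)] an elliptic tail, with $\rho\geq\frac14$, or with $\rho=\frac16$ and contribution $\frac13$ to $\alpha$;
\item[(2)] an elliptic curve with two branches, with $\rho\in\{\frac14,\frac12\}$ and contribution $1-\rho$;
\item[(3)] a curve of genus two with one branch, with $\rho=\frac12$ and contribution $1-\rho$.
\end{itemize}
If a component of type (1) meets one on which $\sigma$ is trivial, then $w_e=4$ gives the inequality. Otherwise there is a component $Z$ of type (2) or (3), and it is unique because $\alpha<1$. Since the genus is at least $4$, the curve $Z$ meets components on which $\sigma$ is trivial either at two nodes or at a separating node. These nodes contribute at least $\rho$, and the inequality follows.
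\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Let $s$ be a section of $k(K-3\delta_1)$, with $k$ divisible. It suffices to show that $s$ is regular along every prime divisor $v$ of a smooth projective model of $\R_{g,2n}$. We view $s$ as a section of the pull-back of $k(K_\H+\delta)$. As such it vanishes at least on $k(\frac12\delta_0+4\delta_1+\delta')$.

By \cite{Ra}, $\H$ is smooth and $\H\to\Mb_g$ is log smooth. More precisely, the smoothing parameters $t_e$ of the nodes are locally products of one or two coordinates on $\H$, in disjoint sets of variables.

Let $t$ be a local equation of $v$. After a base change $t=\tau^m$ we get a $\mu_m$-equivariant map to a chart of $\Rb$, with $\mu_m$ injecting into the stabilizer of the limit point. Since $\Rb\to\Mb_g$ is representable, $\mu_m$ acts faithfully on the limit stable curve $C$. We normalize $v(t)=1$. Let $A\geq0$ be the order of vanishing of a local generator of $K_\H+\delta$, viewed as a logarithmic form along $v$. The order of $s$ along $v$ is at least $k(A-1+\sum w_ev(t_e))$. So we must show that
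\begin{equation}\label{goal}
A+\sum w_ev(t_e)\geq1 .
\end{equation}

If $m=1$, then $A$ and the $v(t_e)$ are integers. So \eqref{goal} can only fail if $A=0$ and $\sum v(t_e)\leq1$. Then $v$ is a log canonical place of the normal crossing pair $(\H,\delta)$ with $v(\delta)\leq1$. It is thus a boundary divisor of $\Rb$, and $s$ is regular along it by assumption.

If $m>1$, let $\sigma$ be the automorphism of $C$ corresponding to $\tau\mapsto e^{2\pi i/m}\tau$. By log smoothness, a generator of $K_\H+\delta$ has the form $\beta_1\wedge\dots\wedge\beta_{3g-3}\wedge\beta$. Here $\beta$ is a logarithmic form, and the $\beta_j$ are logarithmic $1$-forms on the deformation space of $C$ which are eigenvectors of $\sigma$ and give a basis of $H^0(\omega_C^2)$. Logarithmic forms along $v$ have an invariant basis. So a form with eigenvalue $e^{2\pi ia}$, where $0\leq a<1$, is divisible by $t^a$. Hence $A\geq\alpha$, and likewise $v(t_e)\geq a_e$. Now \eqref{goal} follows from Lemma \ref{age}.
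\end{proof}

\end{document}
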